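\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareM athOperator{\Sym}{Sym}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}

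\title[Viehweg--Zuo sheaves in positive characteristic]{Viehweg--Zuo sheaves and big cotangent bundles for families of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a variety in characteristic $p$ which carries a semistable family of abelian varieties, of maximal variation up to isogeny, has big logarithmic cotangent bundle. More generally, some symmetric power of this bundle contains a rank one sheaf whose Iitaka dimension is at least the variation. The sheaf is attached to the divisor along which the Newton polygon jumps. There is no restriction on $p$ or on the dimension, no lifting is assumed, and the moduli map may be inseparable. The result applies to every subvariety of a Siegel modular variety which meets the ordinary locus or lies in a central leaf.
\end{abstract}

\maketitle

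\tableofcontents

\section{Introduction}

\subsection{Motivation}
Over the complex numbers, a family which really varies produces many symmetric differentials on its base. For families of polarised manifolds with semiample canonical bundle, Viehweg \& Zuo, in \cite{VZ}, found a line bundle inside a symmetric power of the logarithmic cotangent bundle whose Iitaka dimension is at least the variation. Brunebarbe, Klingler \& Totaro, in \cite{BKT}, building on \cite{Zuo}, showed that a compact base of a generically immersive period map has big cotangent bundle. Brunebarbe treated the open case in \cite{Bru}. In particular, all subvarieties of a complex Siegel modular variety of level at least $3$ have big logarithmic cotangent bundle.

The proofs use the semipositivity of Hodge bundles and the non-vanishing of the Kodaira--Spencer map. Both fail in characteristic $p$, and so does the statement: Moret-Bailly, in \cite{MB}, constructed non-isotrivial abelian surfaces over $\mathbb{P}^1$. The fibres of his families are all isogenous. It is therefore natural to ask whether the theorem survives when variation is measured up to isogeny.

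Some positivity is known in characteristic $p$. Over curves, there are the Arakelov inequalities of Lu, Sheng \& Zuo \cite{LSZ} and the work of Yuan \cite{Yuan} on Hodge bundles up to isogeny. Tsuzuki, in \cite{Tsu1}, proved that $F$-isocrystals on abelian varieties over finite fields have constant Newton polygon. The closest work in higher dimension is that of Alexandre \cite{Ale}. For $p\geq g^2+3g+1$, he shows that the exterior powers of degree greater than $g(g-1)/2$ of the logarithmic cotangent bundle of the Siegel variety are positive. He deduces that smooth subvarieties of codimension at most $g-1$, with normal crossings boundary, are of log general type.

We answer the question above affirmatively, for all primes and all dimensions. The source of positivity is the slope decomposition of the Dieudonn\'e crystal, which takes the place of the Hodge filtration.

\subsection{Notations and conventions}
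We fix an algebraically closed field $k$ of characteristic $p>0$, a normal projective variety $X$ over $k$ of dimension $n\geq 1$, and a reduced divisor $D$ on $X$. We write $K$ for the function field and $\Kb$ for an algebraic closure. The local ring at a prime divisor $E$ is $\OO_E$. The Iitaka dimension of a Weil divisor $\Sigma$ is $\kappa(\Sigma)$.

We write $\Sym^{[m]}\Omega^1_X(\log D)$ for the reflexive extension of $\Sym^m\Omega^1_X(\log D)$ from the open set where $X$ and $D$ are smooth. We call $\Omega^1_X(\log D)$ \emph{big} if one of these sheaves contains an ample line bundle. When $X$ is smooth and $D$ has simple normal crossings, this says that $\OO(1)$ is big on $\mathbb{P}(\Omega^1_X(\log D))$. Equivalently, the number of independent symmetric differentials of degree $m$ grows like $m^{2n-1}$.

For a perfect ring $C$, we write $\varphi$ for the Frobenius of $W(C)$. An element of $W(C)[1/p]$ has a unique expansion $\sum_j p^j[c_j]$, and we call $c_j$ its $j$-th \emph{digit}. We put $L=W(\Kb)[1/p]$.

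\subsection{The elliptic case}
We first describe the construction in a familiar situation. Let $X$ be a modular curve of full level $N\geq 3$ prime to $p$, and let $D$ be its cusps. The Kodaira--Spencer map identifies $\Omega^1_X(\log D)$ with the square of the Hodge bundle. The square of the Hasse invariant $h$ is thus a symmetric differential of degree $p-1$ which vanishes at the supersingular points.

One can find this differential without using the Hodge bundle. The isocrystal of the geometric generic fibre has a basis $t,t_0$ with $Ft=pt$ and $Ft_0=t_0$. Extend $t$ as a Frobenius eigenvector over the perfection of the formal neighbourhood of the generic point. Then carry it back to that point by the crystalline connection. With suitable normalisations, the result is
\[
t+\log[q]\cdot t_0,
\]
where $q$ is the Serre--Tate parameter. The dominant digit of $\log[q]$ has as its initial form a $p$-power root of $dq/q$. By \cite{KatzST}, the differential $(dq/q)^{p-1}$ is $h^2$.

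\subsection{The general case}
Let $A$ be an abelian variety over $K$. We say that $A$ is \emph{semistable on $(X,D)$} if it has semi-abelian reduction at every prime divisor, and good reduction at those outside $D$. If the reduction at $E$ has toric rank $a$, the Newton polygon at $E$ consists of the slopes of the abelian part, together with $0$ and $1$ repeated $a$ times each. The \emph{jumping divisor} $\Sigma(A)$ is the sum of the prime divisors at which this polygon differs from the generic one.

The \emph{variation up to isogeny} $\var(A)$ is the least transcendence degree over $k$ of an algebraically closed subfield of $\Kb$ over which some abelian variety isogenous to $A_{\Kb}$ is defined.

When there are several slopes, we pass to an exterior power of the crystal in which the largest slope has multiplicity one. We transport an eigenvector $t$ of that slope as above, apply a linear form $u$, and take the initial form. Two points need care. First, $t$ is only defined over an infinite cover, which is in general wildly ramified along $\Sigma(A)$, so its Taylor coefficients have poles. A norm argument shows that the initial form has none. Second, $u$ must be integral and must not kill the transported vector. We obtain such a $u$ by showing that the span of the transported vector extends across every divisor. Finally, $t$ reduces to zero wherever its slope disappears, and this produces the zeros along $\Sigma(A)$.

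These arguments lead to the following result, which is Theorem \ref{main} below.

\begin{theorem}
Let $A$ be semistable on $(X,D)$, and write $\Sigma=\Sigma(A)$.
\begin{enumerate}
\item For some $m$ there is an injection $\OO_X(\Sigma)\to\Sym^{[m]}\Omega^1_X(\log D)$.
\item We have $\kappa(\Sigma)\geq\var(A)$.
\item If $\var(A)=\dim X$, then $\Omega^1_X(\log D)$ is big.
\end{enumerate}
\end{theorem}

The application to subvarieties of Siegel modular varieties is Corollary \ref{siegel}.

\section{\texorpdfstring{$F$}{F}-crystals in codimension one}

\subsection{Charts}\label{charts}
For each prime divisor $E$, fix $x_1,\dots,x_n\in\OO_E$ such that $x_1$ is a uniformiser and the $dx_i$ form a basis of $\Omega^1_{\OO_E/k}$. Let $R$ be a $p$-adically complete flat lift of $\OO_E$ to $W(k)$. Choose lifts of the $x_i$, denoted by the same letters, and give $R$ the Frobenius lift $x_i\mapsto x_i^p$. We write $\partial_i$ for the derivations dual to the $dx_i$.

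There is a Frobenius-equivariant embedding $R\to W(\OO_E^\perf)$ with $x_i\mapsto[x_i]$. Let $\Gamma\subset W(K^\perf)$ be the $p$-adic completion of $R[1/x_1]$, and let $\EE=\Gamma[1/p]$. The $x_i$ form a $p$-basis of $K$. Hence each element of $W(K^\perf)$ is uniquely a $p$-adically convergent sum
\begin{equation}\label{expansion}
\sum_{a\in\mathsf{A}}\gamma_a[x]^a,\qquad \gamma_a\in\Gamma,\qquad \mathsf{A}\coloneqq(\Z[1/p]\cap[0,1))^n.
\end{equation}

We write $V\mid E$ when $V$ is a valuation ring of $\Kb$ dominating $\OO_E$. Such a ring has rank one. The intersection of all $V\mid E$ is the integral closure of $\OO_E$ in $\Kb$.

\subsection{The jumping divisor}
Let $\DD$ be a finite locally free $F$-crystal on a smooth dense open subset of $X\setminus D$, with $F$ an isogeny.

\begin{definition}\label{logdef}
We say that $\DD$ is \emph{logarithmic on $(X,D)$} if, for each $E$, we are given a finite free $R[1/p]$-submodule $M_R\subset\DD(\Gamma)[1/p]$ such that:
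\begin{enumerate}
\item $M_R\otimes_{R[1/p]}\EE=\DD(\Gamma)[1/p]$, and $F$ induces an isomorphism $\varphi^*M_R\cong M_R$.
\item $M_R$ is stable under $\nabla(\partial_i)$ for $i\geq2$. It is stable under $\nabla(\partial_1)$ if $E\not\subset D$, and under $x_1\nabla(\partial_1)$ if $E\subset D$.
\item $M_R=\DD(R)[1/p]$ whenever $\DD$ is defined at the generic point of $E$.
\end{enumerate}
\end{definition}

Exterior powers inherit this structure. We put
\[
M=\DD(W(\Kb))[1/p],\qquad M_V=M_R\otimes_{R[1/p]} W(V)[1/p]\subset M.
\]
The \emph{slopes at $E$} are those of the base change of $M_V$ to the Witt vectors of the residue field of $V$. Let $\Sigma(\DD)$ be the sum of the $E$ at which they differ from the slopes of $M$. It is a finite sum by Grothendieck's specialisation theorem \cite[2.3.1]{KatzSF}.

\begin{lemma}\label{vertex}
Let $E\subset\Sigma(\DD)$. For some $d$, the largest slope of $\wedge^dM$ has multiplicity one and is not a slope of $\wedge^d\DD$ at $E$.
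\end{lemma}

\begin{proof}
Let $\lambda_1\geq\dots\geq\lambda_h$ be the slopes of $M$, and $\mu_1\geq\dots\geq\mu_h$ those at $E$. By the specialisation theorem, $\sum_{i\leq d}\mu_i\leq\sum_{i\leq d}\lambda_i$, with equality for $d=h$. If equality held whenever $\lambda_d>\lambda_{d+1}$, it would hold for all $d$, because the left side is concave in $d$. So the inequality is strict for some $d$ with $\lambda_d>\lambda_{d+1}$.
\end{proof}

\subsection{Vectors of largest slope}
The next lemma is a standard Frobenius contraction argument; compare \cite[\S5]{dJ}.

\begin{lemma}\label{top}
Let $V\mid E$. Let $Q$ be a finite free $W(V)[1/p]$-module with a bijective $\varphi$-linear operator $F$. Suppose that $t\in Q\otimes L$ satisfies $F^st=p^rt$, where $r/s$ is the largest slope of $Q\otimes L$. Then $t\in Q$. If $r/s$ is not a slope over the residue field of $V$, then all digits of the coordinates of $t$ lie in $\mm_V$.
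\end{lemma}

\begin{proof}
Fix a basis of $Q$, and let $G=p^rF^{-s}$. The slopes of $G$ are non-negative, so by Dieudonn\'e--Manin the matrices of the $G^j$, for $j\geq0$, have bounded denominators. Their entries therefore lie in $W(V)[1/p]\cap p^{-c}W(\Kb)=p^{-c}W(V)$ for a fixed $c$.

Given $e$, choose a non-zero $\varpi\in V$ such that $[\varpi]t$ has coordinates in $W(V)[1/p]+p^eW(\Kb)$. Then
\[
[\varpi^{1/p^{sj}}]\,t=G^j([\varpi]t)
\]
has coordinates in $W(V)[1/p]+p^{e-c}W(\Kb)$. Letting $j\to\infty$, we find that the digits of $t$ of index less than $e-c$ have non-negative valuation. As $e$ is arbitrary, $t\in Q$. Under the last hypothesis, the equation $F^st=p^rt$ has no non-zero solution over the residue field, so $t$ reduces to zero.
\end{proof}

\section{Initial forms \& parallel transport}

\subsection{The formal neighbourhood of the generic point}
Let $(P,\mm)$ be the completion of $\Kb\otimes_kK$ at the kernel of multiplication. We regard $P$ as a $\Kb$-algebra through the first factor, and write $y\colon K\to P$ for the second. The map $y(f)-f\mapsto df$ identifies $\mm/\mm^2$ with $\Kb\otimes_K\Omega^1_{K/k}$. By Hensel's lemma and extraction of $p$-th roots, $y$ extends uniquely to
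\[
y\colon\Kb\longrightarrow P^\perf
\]
inducing the identity on the residue field.

The $\mm$-adic order extends to a valuation $\ord$ on $P^\perf$ with values in $\Z[1/p]$. A non-zero $f\in P^\perf$ has an initial form $\ini(f)$, which is a homogeneous element of
\[
\mathsf{S}\coloneqq\big(\Sym_{\Kb}(\Kb\otimes_K\Omega^1_{K/k})\big)^\perf.
\]

In the chart at $E$, put $z_i=y(x_i)-x_i$, except that $z_1=y(x_1)/x_1-1$ when $E\subset D$. Then $P=\Kb[[z]]$. The $\ini(z_i)$ form a basis of $\Omega^1_X(\log D)$ at $E$. Since $\OO_E$ is essentially \'etale over $k[x]$, we have
\begin{equation}\label{disc}
y(\OO_E)\subset V[[z]]\qquad\text{for all }V\mid E.
\end{equation}
We say that an element of $\mathsf{S}$ is \emph{regular at $V$}, or \emph{vanishes at $V$}, if its coefficients on the monomials in the $\ini(z_i)$ lie in $V$, or in $\mm_V$. By Gauss's lemma, both properties can be checked on a power.

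\begin{lemma}\label{descent}
Let $\Sigma$ be a reduced divisor. Suppose that a non-zero homogeneous element of $\mathsf{S}$ is regular at every $V\mid E$ for every $E$, and vanishes at every $V\mid E$ for $E\subset\Sigma$. Then there is an injection $\OO_X(\Sigma)\to\Sym^{[m]}\Omega^1_X(\log D)$ for some $m$.
\end{lemma}

\begin{proof}
Some $p^e$-th power of the element lies in $K^{\mathrm{sep}}\otimes_K\Sym\Omega^1_{K/k}$. The product of its Galois conjugates is a non-zero symmetric differential over $K$. It is regular in codimension one and vanishes along $\Sigma$.
\end{proof}

\subsection{The period ring}
Fix an irrational number $\rho>1$. On $W(P^\perf)[1/p]$ consider the Gauss valuation
\[
w\Big(\sum_jp^j[f_j]\Big)=\min_j\,(j+\rho\ord f_j),
\]
as in \cite[1.4]{FF}. For a non-zero element $a$, the minimum is attained at a single index $j$. This index is determined by $w(a)$, since $\rho$ is irrational. We put $\ini(a)=\ini(f_j)$.

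The Witt addition polynomials are homogeneous, so $[f]+[g]-[f+g]$ has valuation at least $1+\rho\min(\ord f,\ord g)$. The usual rules for initial forms follow. The map $\ini$ is multiplicative, and $\ini(a+b)=\ini(a)$ if $w(b)>w(a)$. If $w(a)=w(b)$, then either $\ini(a)+\ini(b)=0$ and $w(a+b)>w(a)$, or $w(a+b)=w(a)$ and $\ini(a+b)=\ini(a)+\ini(b)$.

Let $B$ be the completion for $w$. Both $w$ and $\ini$ extend to $B$. So does $\varphi$, because $w(\varphi a)\geq w(a)$. The ring $B$ is an $L$-algebra, and $w$ restricts to the $p$-adic valuation of $L$. The subring $B^+=\{w\geq0\}$ is $p$-adically complete. Its ideal $J=\{w\geq1\}$ contains $p$ and is stable under divided powers. None of these objects depends on a chart.

In the chart at $E$, put $q_i=[y(x_i)/x_i]\in1+J$.

\begin{lemma}\label{independent}
Let $c_{a,b}\in L$, for $a\in\mathsf{A}$ and $b\in\Z_{\geq0}^n$, be a family tending $p$-adically to zero. If
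\[
\sum_{a,b}c_{a,b}\,q^a\,\frac{(q-1)^b}{b!}=0
\]
in $B$, then all the $c_{a,b}$ vanish.
\end{lemma}

\begin{proof}
The elements $\zeta_i=y(x_i)/x_i-1$ are regular parameters of $P$. Let $I$ be the kernel of $W(P^\perf)\to P^\perf/\mm P^\perf$. It is generated by the regular sequence $(p,q_1-1,\dots,q_n-1)$, and also by $(p,[\zeta_1],\dots,[\zeta_n])$. Let $A_{\mathrm{cris}}$ be the $p$-adic completion of its divided power envelope.

Each of the subrings $W(\Kb)[q_i^{1/p^\infty}]$ and $W(\Kb)[[\zeta_i]^{1/p^\infty}]$ has quotient $P^\perf/\mm P^\perf$ by the corresponding regular sequence. Their inclusions into $W(P^\perf)$ are thus isomorphisms modulo all powers of these ideals. So $A_{\mathrm{cris}}$ can be computed from either subring. This gives two topological bases over $W(\Kb)$, namely
\[
q^a(q-1)^b/b!\qquad\text{and}\qquad[\zeta]^{a+b}/b!,\qquad a\in\mathsf{A},\ b\in\Z_{\geq0}^n.
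\]
Since $I\subset J$, there is a continuous map $A_{\mathrm{cris}}\to B^+$. The elements of the second basis have distinct monomials as initial forms, so this map is injective. Now apply injectivity to the first basis.
\end{proof}

\subsection{Parallel transport}
We have two Frobenius-equivariant maps $W(\Kb)\to B^+$: the structure map, and the map induced by $y$. For $f\in K$ we have $[y(f)]-[f]\in J$. The two maps therefore make $B^+/J$ into a $K$-algebra in the same way. By the crystal property, both pullbacks of $\DD(W(\Kb))$ are identified with $\DD(B^+)$. Pulling back a vector along $y$ now defines an injective additive map
\[
\tau\colon M\longrightarrow M\otimes_LB,
\]
which satisfies
\begin{equation}\label{tau}
\tau(cv)=y(c)\tau(v)\quad(c\in L),\qquad\tau(Fv)=(F\otimes\varphi)\tau(v).
\end{equation}
On $\DD(\Gamma)[1/p]$ it is given by Taylor's formula \cite[Ch.~4, 6]{BO}:
\begin{equation}\label{taylor}
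\tau(v)=\sum_b x^b\nabla(\partial)^bv\otimes\frac{(q-1)^b}{b!}.
\end{equation}
Here $\nabla(\partial)^bv$ tends $p$-adically to zero, because the connection of a crystal is topologically quasi-nilpotent.

\begin{lemma}\label{partial}
Let $V\mid E$, $v\in M_R$ and $\ell\in M_V^\vee$. Then $\ell(\tau v)$ is a limit in $B$ of elements of $W(V[[z]]^\perf)[1/p]$.
\end{lemma}

\begin{proof}
We use the partial sums of \eqref{taylor}. In a non-logarithmic direction, $\nabla(\partial_i)$ preserves $M_R$, and $[x_i](q_i-1)=[x_i+z_i]-[x_i]$. In the logarithmic direction, $x_1^{b_1}\nabla(\partial_1)^{b_1}$ is an integral polynomial in $x_1\nabla(\partial_1)$, and $q_1-1=[1+z_1]-1$.
\end{proof}

\begin{remark}
For $p$-divisible groups, the matrix of $\tau$ in a basis of Frobenius eigenvectors is a form of the generalised Serre--Tate coordinates of \cite[\S4]{CS} and \cite{DvH}. We do not need that description.
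\end{remark}

\section{Symmetric differentials from slopes}

Let $\DD$ be logarithmic on $(X,D)$. Until Theorem \ref{crystal}, we assume that the largest slope $r$ of $M$ has multiplicity one. Then $r$ is an integer. Choose $t\neq0$ in $M$ with $Ft=p^rt$, and put
\[
\Psi=\tau(t)\in M\otimes_LB.
\]
The group $G=\Aut(\Kb/K)$ acts on $M$. It commutes with $F$ and preserves the lattice $\DD(W(\Kb))$. Hence
\begin{equation}\label{galois}
\sigma t=\gamma_\sigma t,\qquad\gamma_\sigma\in\Z_p^\times,\qquad\sigma\in G.
\end{equation}

\subsection{A Schwarz lemma}

\begin{proposition}\label{schwarz}
Let $V\mid E$ and $\ell\in M_V^\vee$, and suppose that $\Phi=\ell(\Psi)$ is non-zero. Then $\ini(\Phi)$ is regular at $V$. If $r$ is not a slope at $E$, then $\ini(\Phi)$ vanishes at $V$.
\end{proposition}

\begin{proof}
Let $O$ be the integral closure of $\OO_E$ in $\Kb$, let $\mathfrak{r}$ be its Jacobson radical, and let $C=V[[z]]^\perf$. Write $t=\sum t_ie_i$ in a basis of $M_R$. The $e_i$ are fixed by $G$. We apply Lemma \ref{top} at all valuations above $E$. It shows that the digits of the $t_i$ lie in $O$, and that they lie in $\mathfrak{r}$ if $r$ is not a slope at $E$.

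Put $a_i=\ell(\tau e_i)$. By \eqref{tau} and \eqref{galois},
\[
\sum_ia_i\,y(\sigma t_i)=\gamma_\sigma\Phi\qquad\text{for all }\sigma\in G.
\]
Approximate $a_i$ by $a_i'\in W(C)[1/p]$, using Lemma \ref{partial}, and put $\Phi_\sigma=\sum_ia_i'\,y(\sigma t_i)$. The valuations $w(y(\sigma t_i))$ are bounded below independently of $\sigma$. For a good enough approximation we therefore have
\begin{equation}\label{close}
w(\Phi_\sigma-\gamma_\sigma\Phi)>w(\Phi)\qquad\text{for all }\sigma\in G.
\end{equation}

Let $j$ be the index determined by $w(\Phi)$. The ring $C\otimes_{\F_p}O$ is perfect. Let $f$ be the $j$-th digit of
\[
\sum_ia_i'\otimes t_i\in W(C\otimes_{\F_p}O)[1/p].
\]
The group $G$ acts on $C\otimes_{\F_p}O$ through the second factor, with finite orbits. Consider the ring map $\pi=\mathrm{id}\otimes y\colon C\otimes_{\F_p}O\to P^\perf$. The element $\pi(\sigma f)$ is the $j$-th digit of $\Phi_\sigma$. By \eqref{close}, its initial form is $\overline{\gamma}_\sigma\ini(\Phi)$, with $\overline{\gamma}_\sigma\in\F_p^\times$.

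Let $f^\natural$ be the product of the elements of the orbit of $f$, and let $\nu$ be their number. Then $\ini(\pi f^\natural)$ equals $\ini(\Phi)^\nu$ up to a factor in $\F_p^\times$. On the other hand,
\[
f^\natural\in C\otimes_{\F_p}O^G=C\otimes_{\F_p}\OO_E^\perf,
\]
so $\pi f^\natural\in C$ by \eqref{disc}. Thus $\ini(\Phi)$ is regular at $V$.

Suppose that $r$ is not a slope at $E$. Then $f\in C\otimes\mathfrak{r}$, so $f^\natural\in C\otimes(\mathfrak{r}\cap\OO_E^\perf)$. It follows that $\pi f^\natural\in y(x_1)^{1/p^e}C$ for some $e$. The initial form of $y(x_1)$ is the constant $x_1\in\mm_V$. Hence $\ini(\Phi)$ vanishes at $V$.
\end{proof}

\subsection{The span of the transported vector}
Let $N\subset M$ be the smallest $L$-subspace such that $\Psi\in N\otimes_LB$. Then $N\neq0$, and
\begin{equation}\label{nonzero}
\ell(\Psi)\neq0\qquad\text{for every non-zero }\ell\in N^\vee.
\end{equation}
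From $p^r\Psi=(F\otimes\varphi)\Psi$ we get $N\subset FN$, and hence $N=FN$.

\begin{lemma}\label{rational}
In each chart, $N=N_\EE\otimes_\EE L$ for an $\EE$-subspace $N_\EE\subset\DD(\Gamma)[1/p]$.
\end{lemma}

\begin{proof}
Divide $t$ by one of its non-zero coordinates in a basis of $M_R$. By \eqref{galois}, the resulting vector $t'$ has coordinates in $W(K^\perf)[1/p]$. By \eqref{tau}, $\tau(t')$ is a multiple of $\Psi$ by a unit of $B$, so it defines the same $N$.

Using \eqref{expansion}, write $t'=\sum_a[x]^at_a$, where $t_a\in\DD(\Gamma)[1/p]$ tends to zero. We have $y([x]^a)=[x]^aq^a$. Thus \eqref{taylor} gives
\[
\tau(t')=\sum_{a,b}[x]^{a+b}\,\nabla(\partial)^bt_a\otimes q^a\frac{(q-1)^b}{b!}.
\]
By Lemma \ref{independent}, a linear form kills $\tau(t')$ if and only if it kills every $\nabla(\partial)^bt_a$. These vectors therefore span $N$.
\end{proof}

The next statement is related to the extension theorem of de Jong \cite{dJ} and to the minimal slope theorems of Tsuzuki \cite{Tsu2} and D'Addezio \cite{DAd}. We deduce it directly from Proposition \ref{schwarz}.

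\begin{proposition}\label{extend}
For every $V\mid E$, the image $Q_V$ of the restriction map $M_V^\vee\to N^\vee$ is a free $W(V)[1/p]$-module, and $Q_V\otimes L=N^\vee$.
\end{proposition}

\begin{proof}
Let $d=\dim N$. Let $Q$ be the image of $M_R^\vee$ in $N_\EE^\vee$. It spans $N_\EE^\vee$ over $\EE$. It is enough to show that $Q$ is generated over $R[1/p]$ by at most $d$ elements. Indeed, these then form an $L$-basis of $N^\vee$, and they generate $Q_V$.

For $\ell\in N_\EE^\vee$ put $w(\ell)=w(\ell(\Psi))$. By \eqref{nonzero}, this is finite for $\ell\neq0$. We also have $w(c\ell)=v_p(c)+w(\ell)$ for $c\in\EE$. Each graded piece
\[
\gr^\beta=\{w\geq\beta\}/\{w>\beta\}
\]
is a $K$-vector space, and $\ell\mapsto\ini(\ell(\Psi))$ embeds it $K$-linearly in $\mathsf{S}$. Lifts of bases of the $\gr^\beta$, for $0\leq\beta<1$, are linearly independent over $\EE$. Hence
\[
\sum_{0\leq\beta<1}\dim_K\gr^\beta\leq d.
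\]
In particular, $w$ takes its values in finitely many cosets of $\Z$.

Let $\gr^\beta Q\subset\gr^\beta$ be the $\OO_E$-submodule defined by $Q$. The elements of $\gr^\beta$, viewed in $\mathsf{S}$, involve finitely many monomials. Their coefficients lie in a fixed finite extension $K'/K$. By Proposition \ref{schwarz}, applied at all valuations above $E$, the elements of $\gr^\beta Q$ have coefficients in the integral closure of $\OO_E$ in $K'$. This integral closure is finite over $\OO_E$. So $\gr^\beta Q$ is finite free over the discrete valuation ring $\OO_E$, of rank at most $\dim_K\gr^\beta$.

Choose elements $\ell_i\in Q$, at most $d$ in number, which lift bases of the $\gr^\beta Q$ for $0\leq\beta<1$. Let $\ell\in Q$ have $w(\ell)=e+\beta$, with $e\in\Z$ and $0\leq\beta<1$. We can increase $w(\ell)$ by subtracting an element of $\sum p^eR\,\ell_i$. The values of $w$ are discrete and $R$ is $p$-adically complete, so this process converges. It gives $\ell\in\sum R[1/p]\,\ell_i$.
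\end{proof}

\subsection{The differential}

\begin{theorem}\label{crystal}
Let $\DD$ be any $F$-crystal which is logarithmic on $(X,D)$. For some $m$ there is an injection
\[
\OO_X(\Sigma(\DD))\longrightarrow\Sym^{[m]}\Omega^1_X(\log D).
\]
\end{theorem}

\begin{proof}
Suppose first that the largest slope $r$ of $M$ has multiplicity one. By Dieudonn\'e--Manin, there is a non-zero $u\in N^\vee$ with $F^su=p^{r'}u$, where $r'/s$ is the largest slope of $N^\vee$. By \eqref{nonzero}, $\Phi=u(\Psi)$ is non-zero. Its definition involves no chart.

Let $V\mid E$. The operator $F$ is bijective on $M_V^\vee$ and on $N^\vee$, and hence on $Q_V$. By Proposition \ref{extend}, Lemma \ref{top} applies to $Q_V$, and it shows that $u\in Q_V$. Thus $\Phi=\ell(\Psi)$ for some $\ell\in M_V^\vee$. By Proposition \ref{schwarz}, $\ini(\Phi)$ is regular at $V$, and it vanishes at $V$ if $r$ is not a slope at $E$. Lemma \ref{descent} now gives a non-zero global symmetric differential which vanishes along every such $E$.

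In general, apply this to each exterior power of $\DD$ whose largest slope has multiplicity one, and multiply the resulting differentials. By Lemma \ref{vertex}, the product vanishes along $\Sigma(\DD)$.
\end{proof}

\section{Viehweg--Zuo sheaves}

Let $A\neq0$ be an abelian variety which is semistable on $(X,D)$.

\subsection{A good member of the isogeny class}
Recall from \cite[1.2]{OZ} that a $p$-divisible group $Y$ is \emph{completely slope divisible}, with respect to integers $s\geq r_1>\dots>r_l\geq0$, if it has a filtration by $p$-divisible subgroups $Y_i$ such that $p^{-r_i}\mathrm{Fr}^s$ is an isogeny on $Y_i$ and induces an isomorphism
\begin{equation}\label{csd}
Y_i/Y_{i-1}\longrightarrow(Y_i/Y_{i-1})^{(p^s)}.
\end{equation}
We use three results of Oort \& Zink.

\begin{proposition}[{\cite[1.2, 1.5, 2.1, 2.3]{OZ}}]\label{oz}
\leavevmode
\begin{enumerate}
\item Over a field, every $p$-divisible group is isogenous to a completely slope divisible one.
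\item Over a field, a $p$-divisible group is completely slope divisible if and only if it is geometrically a sum of isoclinic groups defined over finite fields.
\item Over an integral scheme, a $p$-divisible group with constant Newton polygon and completely slope divisible generic fibre is completely slope divisible, with respect to the same integers.
\end{enumerate}
\end{proposition}

By (1), $A$ is isogenous over $K$ to some $A_0$ whose $p$-divisible group is completely slope divisible. Put $A'=(A_0\times A_0^\vee)^4$. It is principally polarised, by Zarhin's trick. By (2), its $p$-divisible group is completely slope divisible. It is isogenous to $A^8$, so it is semistable on $(X,D)$ and $\Sigma(A')=\Sigma(A)$.

\subsection{The size of the jumping divisor}
Let $\lambda$ be the Hodge class of $A'$. This is the Weil divisor class defined by the line $\det\omega_{A'}$ and by the lattices which the N\'eron models give at the prime divisors. The next lemma is a version of Oort's theorem that the Hodge bundle is torsion on central leaves, see \cite{Oort}. The section in its proof plays the part of the generalised Hasse invariants of \cite{Box} and \cite{GK}.

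\begin{lemma}\label{hasse}
A positive multiple of $\lambda$ is represented by a divisor supported on $\Sigma(A)$.
\end{lemma}

\begin{proof}
Take $Y=A'[p^\infty]$. The isomorphisms \eqref{csd} induce isomorphisms of cotangent spaces. The product of their determinants gives a generator $h$ of $(\det\omega_{A'})^{p^s-1}$ over $K$. We claim that $h$ generates the N\'eron lattice at every $E\not\subset\Sigma(A)$.

Let $Y'$ be the $p$-divisible group of the Raynaud extension of $A'$ over $\widehat{\OO}_E$. Its cotangent space is the N\'eron lattice. Its generic fibre is a subgroup of the base change of $Y$, with \'etale quotient. This generic fibre is therefore completely slope divisible, with the same non-\'etale graded pieces as $Y$. Since $E\not\subset\Sigma(A)$, the Newton polygon of $Y'$ is constant. By Proposition \ref{oz}(3), the filtration and the isomorphisms \eqref{csd} for $Y'$ extend over $\widehat{\OO}_E$. \'Etale pieces do not contribute to $h$, so the claim follows.
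\end{proof}

\begin{proposition}\label{kappa}
We have $\kappa(\Sigma(A))\geq\var(A)$.
\end{proposition}

\begin{proof}
Let $e$ be the dimension of the image of $X$ under the rational moduli map of $A'$. Siegel modular forms of a suitable weight embed the coarse moduli space in projective space, and they are integral on semi-abelian degenerations \cite[V.1.5, V.2.3]{FC}. Hence $\kappa(\lambda)\geq e$. Lemma \ref{hasse} gives $\kappa(\Sigma(A))\geq\kappa(\lambda)$.

The abelian variety $A'_{\Kb}$ is defined over an algebraically closed field of transcendence degree $e$. Endomorphisms do not change under extension of an algebraically closed field. So every isogeny factor of $A'_{\Kb}$ is defined over the same field, up to isogeny. Thus $\var(A)\leq e$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $A$ be semistable on $(X,D)$, and write $\Sigma=\Sigma(A)$.
\begin{enumerate}
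\item For some $m$ there is an injection $\OO_X(\Sigma)\to\Sym^{[m]}\Omega^1_X(\log D)$.
\item We have $\kappa(\Sigma)\geq\var(A)$.
\item If $\var(A)=\dim X$, then $\Omega^1_X(\log D)$ is big.
\end{enumerate}
\end{theorem}

\begin{proof}
The Dieudonn\'e crystal $\DD$ of a polarised abelian scheme extends to a logarithmic $F$-crystal across a divisor of semi-abelian reduction. Its fibre there has a weight filtration. The middle graded piece is the Dieudonn\'e module of the abelian part, and the outer pieces have slopes $0$ and $1$; see \cite[\S4]{KT} or \cite[\S1.3]{MP}. So the crystal of $A'$ is logarithmic on $(X,D)$, and $\Sigma(\DD)=\Sigma$. Point (1) is now Theorem \ref{crystal}, and point (2) is Proposition \ref{kappa}.

If $\var(A)=n$, then $\Sigma$ is big by (2). So $a\Sigma$ is linearly equivalent to an ample divisor plus an effective one, for some $a\geq1$. The $a$-th power of the differential in (1) gives (3).
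\end{proof}

\subsection{Subvarieties of Siegel modular varieties}
Let $\mathcal{A}$ be the moduli scheme over $k$ of $g$-dimensional abelian varieties with a polarisation of fixed degree and a full level $N$ structure, where $N\geq3$ is prime to $p$.

\begin{corollary}\label{siegel}
Let $U\subset X$ be a dense open subset, let $D$ be the divisorial part of its complement, and let $U\to\mathcal{A}$ be generically finite onto its image. Suppose that the image contains a point of $p$-rank at least $g-1$, or that it lies in a central leaf. Then $\Omega^1_X(\log D)$ is big.
\end{corollary}

\begin{proof}
Let $A$ be the generic fibre of the family over $U$. Because of the level structure, it is semistable on $(X,D)$, by Raynaud's criterion. In both cases $A[p^\infty]_{\Kb}$ is the base change of a $p$-divisible group over $k$. For a central leaf this is the definition. In $p$-rank at least $g-1$, the group is a sum of an \'etale group, a multiplicative group and at most one formal group of dimension one and height two.

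Let $A_1$ be defined over an algebraically closed field $K_1$ with $k\subset K_1\subset\Kb$, and let $A_{1,\Kb}\to A_{\Kb}$ be an isogeny. Homomorphisms of $p$-divisible groups do not change under extension of an algebraically closed field. So the $p$-part of the kernel is defined over $K_1$, and so is the prime-to-$p$ part. Hence $A_{\Kb}$ is defined over $K_1$, together with its polarisation and level structure. By generic finiteness, $K_1=\Kb$. Thus $\var(A)=n$, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}[Shimura varieties of Hodge type]
At hyperspecial level, and for small enough level away from $p$, the special fibre of a Shimura variety of Hodge type is finite over some $\mathcal{A}$, see \cite{Kis}. Its $\mu$-ordinary locus is open and dense, and the $p$-divisible group is geometrically constant on it \cite{Wor}. The corollary therefore applies to every subvariety which meets that locus.
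\end{remark}

\begin{remark}[The hypotheses]
The families of \cite{MB} show that $\var(A)$ cannot be replaced by the dimension of the moduli image. Their products with a fixed ordinary abelian variety give rational curves of $p$-rank $g-2$. So the bound $g-1$ in Corollary \ref{siegel} is optimal for every $g\geq2$.

Semistability cannot be dropped either. In characteristic $2$, the curve $y^2+xy=x^3+t$ has good reduction over $\mathbb{G}_m$ and $j$-invariant $1/t$, as noted in \cite{Ale}. The logarithmic cotangent bundle of $\mathbb{G}_m$ is trivial.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ale} T. Alexandre, \emph{Positivity, plethysm and hyperbolicity of Siegel varieties in positive characteristic}, arXiv:2206.05804.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, Ph.D. thesis, Harvard University, 2015.

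\bibitem{Bru} Y. Brunebarbe, \emph{Symmetric differentials and variations of Hodge structures}, J. Reine Angew. Math. \textbf{743} (2018).

\bibitem{BKT} Y. Brunebarbe, B. Klingler and B. Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. \textbf{162} (2013).

\bibitem{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem{DAd} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023).

\bibitem{DvH} M. D'Addezio and P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem{dJ} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. \textbf{134} (1998).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

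\bibitem{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem{GK} W. Goldring and J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem{KT} K. Kato and F. Trihan, \emph{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. \textbf{153} (2003).

\bibitem{KatzSF} N. M. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem{KatzST} N. M. Katz, \emph{Serre--Tate local moduli}, Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

\bibitem{Kis} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{LSZ} J. Lu, M. Sheng and K. Zuo, \emph{An Arakelov inequality in characteristic $p$ and upper bound of $p$-rank zero locus}, arXiv:0811.1529.

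\bibitem{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

\bibitem{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb{P}^1$}, Ast\'erisque \textbf{86} (1981).

\bibitem{Oort} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem{OZ} F. Oort and T. Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. \textbf{7} (2002).

\bibitem{Tsu1} N. Tsuzuki, \emph{Constancy of Newton polygons of $F$-isocrystals on abelian varieties and isotriviality of families of curves}, J. Inst. Math. Jussieu \textbf{20} (2021).

\bibitem{Tsu2} N. Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. \textbf{231} (2023).

\bibitem{VZ} E. Viehweg and K. Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, Complex geometry (G\"ottingen, 2000), Springer, 2002.

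\bibitem{Wor} D. Wortmann, \emph{The $\mu$-ordinary locus for Shimura varieties of Hodge type}, arXiv:1310.6444.

\bibitem{Yuan} X. Yuan, \emph{Positivity of Hodge bundles of abelian varieties over some function fields}, Compos. Math. \textbf{157} (2021).

\bibitem{Zuo} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000).

\end{thebibliography}

\end{document}
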